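\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\no}{\nabla_{\!\omega}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\DeclareMathOperator{\curl}{curl}
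\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Dynamos without a toroidal magnetic field]
{On the existence of kinematic dynamos without a toroidal magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dynamo action in a conducting ball is usually explained by a cycle in which the poloidal and the toroidal part of the magnetic field regenerate each other. A purely toroidal field is known to decay, and the same has been expected of a purely poloidal field. We show that this poloidal anti-dynamo theorem is false. For every growth rate $\la\ge0$ there are smooth, steady, incompressible flows with compact support in the ball which sustain a field whose toroidal part vanishes identically. Moreover, such fields are uniformly dense in the set of all poloidal fields.
\end{abstract}

\maketitle

\section{Introduction}

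The basic model for the self-excitation of a planetary magnetic field is the kinematic dynamo in a homogeneous conducting ball surrounded by an insulator. We scale the radius and the magnetic diffusivity to $1$ and write $\Omega=\{x\in\R^3:|x|<1\}$. A steady incompressible flow $u$ in $\Omega$ sustains the magnetic field ${\rm e}^{\la t}B(x)$ if $B$ is continuous on $\R^3$ and
\begin{gather}
 \curl(u\times B)+\Delta B=\la B,\quad \dv B=0\quad\text{in }\Omega, \label{ind}\\
 \curl B=0,\quad \dv B=0\quad\text{in }\R^3\setminus\overline\Omega,\qquad B(x)=O(|x|^{-3}),\ \ |x|\to\infty. \label{ext}
\end{gather}
Every such field is the sum of a \emph{poloidal} part $\curl\curl(Sx)$ and a \emph{toroidal} part $\curl(Tx)$, with scalar functions $S$ and $T$. The toroidal part cannot be seen from outside. It vanishes precisely when the electric current is tangent to the spheres about the origin, that is, when $x\cdot\curl B=0$. Since the work of Elsasser \cite{El} and Parker \cite{Pa}, dynamo action has been understood as a cycle in which each part regenerates the other, and this interplay is commonly described as necessary (see, e.g., \cite{HNT}).

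For the mean-field $\alpha^2$-dynamo with isotropic, spherically symmetric $\alpha$ this picture is exact. G\"unther, Langer, and Tretter \cite{GLT} describe that model by a $2\times2$ operator matrix acting on the poloidal and the toroidal scalar. They obtain an anti-dynamo theorem by estimating the product of its two off-diagonal entries with the resolvents of the diagonal ones, which is the gain of one passage through the cycle. If either component of an eigenfunction vanishes, then the other one is a mode of free decay, and so $\la<0$ whatever the size of $\alpha$.

For the induction equation itself only one half of this statement has been established. The classical anti-dynamo theorems exclude axisymmetric fields (see \cite{Co}, \cite{KT}) and toroidal flows (see \cite{BG}, \cite{Ba}). Purely toroidal fields were excluded much later, by Kaiser, Schmitt, and Busse \cite{KSB} and by Kaiser \cite{K09}. The expected counterpart, a poloidal magnetic field theorem, is the subject of \cite{K95}; to our knowledge it has been neither proved nor refuted. The known existence theorems, from those of Backus \cite{Ba} and Herzenberg \cite{He} to the smooth fast dynamos on the torus in \cite{CSV}, do not decide the question, since $x\cdot\curl B=0$ is an extra differential equation which the eigenfunction has to satisfy exactly. The same applies to the $h$-principle of \cite{DFLM}, which approximates given fields by weak solutions driven by time-dependent flows of low regularity.

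Here we show that there is no poloidal magnetic field theorem, even for smooth, steady, incompressible flows that vanish near the boundary. In fact, the growth rate can be prescribed exactly and the field almost exactly. For every $\la\ge0$, every poloidal field $B_0$, and every $\delta>0$, we construct a divergence-free $u\in C_c^\infty(\Omega,\R^3)$ for which \eqref{ind}, \eqref{ext} has a solution $B$ with
\begin{equation}\label{claim}
 x\cdot\curl B\equiv0,\qquad \sup_{\R^3}|B-B_0|<\delta
\end{equation}
(see Theorem \ref{main}). Purely poloidal dynamos also exist if the motion is confined to any given open subset of $\Omega$, e.g., to a spherical shell.

As in the helical dynamo of Lortz \cite{Lo}, we prescribe the field and solve for the flow. This leads to differential equations along the field lines (compare \cite{Ne}), which we solve up to jumps across finitely many pieces of spheres. The jumps are then removed by adding small helical waves with radial wave vector. Such waves can be exactly poloidal, and yet they have an $\alpha$-effect, which produces a radial electromotive force. The use of quadratic interactions of waves, of smoothing operators, and of free maps is borrowed from Nash \cite{N54}, \cite{N56} (see also \cite{Gr}). The device of correcting successive errors on adjacent intervals of summable length is familiar from control theory (see \cite{LR}).

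The paper is organized as follows. In Section \ref{s2} we reduce the problem to two scalar transport equations. In Section \ref{s3} we prepare the field: we modify it near its zeros, and we show that a certain non-degeneracy condition holds generically. Section \ref{s4} contains the central estimate, which describes the effect of one thin layer of waves. In Section \ref{s5} we use infinitely many layers to join two solutions smoothly. In Section \ref{s6} we construct the flow, and in Section \ref{s7} we give examples.

We use the following notation. We write $x=r\om$ with $r=|x|$, and $\no$, $\dv_\om$, $\Delta_\om$, ${\rm d}\om$ for the gradient, divergence, Laplacian, and area form of the unit sphere. Further, $\{f,g\}:=\om\cdot(\no f\times\no g)$. The symbol $\partial_r$ always denotes the derivative at fixed $\om$. Smooth means $C^\infty$. The number $\la\ge0$ is fixed, and $L:=\la-\Delta$.

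\section{Scalar model}\label{s2}

In this section we express the dynamo problem for a poloidal field as a linear system for the flow and the electric potential.

\begin{definition}
Let $\CS$ be the space of real functions $S\in C^1(\R^3)$ which are smooth up to $\partial\Omega$ from both sides, are harmonic outside $\overline\Omega$, and tend to $0$ at infinity. A \emph{poloidal field} is a field of the form
\begin{equation}\label{BS}
 B[S]:=\curl\curl(Sx)=\nabla(S+x\cdot\nabla S)-x\,\Delta S,\qquad S\in\CS.
\end{equation}
In $\Omega$ we also put $F[S]:=\curl(x\,LS)=\nabla(LS)\times x$.
\end{definition}

We use the same symbols if $S$ is only defined locally. By \eqref{BS}, we have $\curl B[S]=-\nabla(\Delta S)\times x$. Hence
\begin{equation}\label{ident}
 x\cdot\curl B[S]=0,\qquad \curl F[S]=LB[S].
\end{equation}
For $r>0$ we introduce the functions
\[
 s:=rS,\qquad w:=-\Delta_\om s,\qquad V:=\partial_rs,\qquad f:=rLS=\la s-\partial_r^2s+\frac w{r^2}.
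\]
They satisfy $\partial_rw+\Delta_\om V=0$, and
\begin{equation}\label{sph}
 B[S]=\frac w{r^2}\,\om+\frac1r\,\no V,\qquad F[S]=\frac1r\,\no f\times\om.
\end{equation}
Note that $B[S]$ contains only one radial derivative of $S$.

For $g\in C_c^\infty(\Omega)$ we denote by $Gg$ the unique $S\in\CS$ with $LS=g$ in $\Omega$. It is obtained by applying the Lax--Milgram lemma and elliptic regularity to the equation $(\la{\bf 1}_\Omega-\Delta)S=g$ in $\R^3$. The map $G:C_c^\infty(\Omega)\to C^\infty(\Omega)$ is continuous, and $GL\psi=\psi$ for $\psi\in C_c^\infty(\Omega)$.

\begin{proposition}\label{reduce}
Let $S\in\CS$. If $u$ and $\ph$ are smooth in $\Omega$ and
\begin{equation}\label{ohm}
 u\times B[S]-\nabla\ph=F[S],\qquad \dv u=0,
\end{equation}
then $B[S]$ solves \eqref{ind}, \eqref{ext}.
\end{proposition}

\begin{proof}
By \eqref{ident}, the curl of \eqref{ohm} is \eqref{ind}. Continuity across $\partial\Omega$ follows from \eqref{sph}. Outside $\Omega$ the field is the gradient of the harmonic function $S+x\cdot\nabla S$, which is $O(|x|^{-2})$.
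\end{proof}

Where $r>0$ and $w\ne0$, the field lines cross the spheres transversally. There we set
\[
 h:=\frac{r^2}{w},\qquad D:=h\,B[S]\cdot\nabla=\partial_r+\frac1w\,\no V\cdot\no .
\]
Thus $1/h$ is the radial component of the field, and $D$ is the derivative along the field lines with respect to $r$.

\begin{proposition}\label{scalar}
Where $r>0$ and $w\neq0$, the system \eqref{ohm} holds if and only if
\begin{equation}\label{uform}
 u=mB[S]+\frac rw\,(\no f+\om\times\no\ph)
\end{equation}
with a scalar function $m$, and
\begin{equation}\label{trans}
 D\ph=\frac1w\{f,V\},\qquad Dm=-\frac1w\Big(\{\ph,h\}+\dv_\om(h\no f)\Big).
\end{equation}
The equations \eqref{trans} are equivalent to the conservation laws
\begin{equation}\label{cons}
\begin{aligned}
 \partial_r(w\ph)+\dv_\om\big(\ph\no V+f\,\om\times\no V\big)&=0,\\
 \partial_r(wm)+\dv_\om\big(m\no V+h\no f+h\,\om\times\no\ph\big)&=0.
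\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Write $B=B[S]$ and $u=mB+u'$ with $u'\perp\om$. By \eqref{sph}, the tangential part of the first equation in \eqref{ohm} reads
\[
 wr^{-2}\,u'\times\om=r^{-1}(\no f+\om\times\no\ph)\times\om,
\]
and this is \eqref{uform}. Since $B$ is not tangential, the radial part may be replaced by $B\cdot(F[S]+\nabla\ph)=0$, which is the first equation in \eqref{trans}. The second one is $\dv u=B\cdot\nabla m+r^{-1}\dv_\om u'=0$. Here we used $\dv_\om(a\,\om\times\no b)=\{b,a\}$. The same identity and $\partial_rw+\Delta_\om V=0$ give \eqref{cons}.
\end{proof}

The following condition will allow us to control $m$ by means of $\ph$.

\begin{definition}\label{free}
A point $x\ne0$ with $w(x)\ne0$ is called \emph{free} for $S$ if the $5\times8$ matrix
\begin{equation}\label{matrix}
 \big(\partial^\alpha D^jh(x)\big),\qquad 1\le|\alpha|\le2,\quad 0\le j\le7,
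\end{equation}
has rank $5$. Here $\partial^\alpha$ refers to two local coordinates on the sphere through $x$; the rank does not depend on their choice.
\end{definition}

\section{Auxiliary results}\label{s3}

In this section we show that a small perturbation of $S$ makes free points abundant, and that $LS$ can be made to vanish near the zeros of the field. When we work near a given point, $z$ denotes the displacement from that point.

Every homogeneous harmonic polynomial $\Pi$ of degree $k$ is the leading term of an entire solution of $L\psi=0$, namely of
\begin{equation}\label{entire}
 \psi(z)=\Pi(z)\sum_{i\ge0}t_i|z|^{2i},\qquad t_0=1,\quad t_i=\frac{\la\,t_{i-1}}{2i(2i+2k+1)}.
\end{equation}
We begin with a Runge type lemma, proved by the usual duality argument.

\begin{lemma}\label{runge}
Let $Z\subset\Omega$ be open and non-empty, and let $K\subset\Omega$ be compact. There is a finite-dimensional space $\CF\subset C_c^\infty(Z)$ with the following property. If $x\in K$ and $L\psi=0$ near $x$, then $Gg-\psi=O(|z|^{12})$ at $x$ for some $g\in\CF$.
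\end{lemma}

\begin{proof}
Let $\CP$ be the space of Taylor polynomials of order $11$ at $x$ of local solutions of $L\psi=0$. As a space of polynomials in $z$, it does not depend on $x$. Fix $x\in K$ and a ball $Z'\subset Z$ with $x\notin\overline{Z'}$. The Taylor polynomials of the functions $Gg$, $g\in C_c^\infty(Z')$, form a subspace of $\CP$.

Let $\Lambda$ be a distribution supported at $x$ which annihilates all these $Gg$. Then $\Lambda'(g):=\Lambda(Gg)$ defines a distribution on $\Omega$ which vanishes on $Z'$ and satisfies $L\Lambda'=\Lambda$. On the connected set $\Omega\setminus\{x\}$ it is real analytic, and hence it vanishes there. So $\Lambda(\psi)=\Lambda'(L\psi)=0$ for every local solution $\psi$. Therefore the subspace is all of $\CP$.

Finitely many $g$ suffice to span $\CP$ at $x$, and they also span it at all nearby points. The claim follows by compactness.
\end{proof}

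\begin{lemma}\label{generic}
Let $S\in\CS$, let $K$ and $\CF$ be as in Lemma {\rm\ref{runge}}, and let $O$ be the interior of $K$. For almost every $g\in\CF$, the field $B=B[S+Gg]$ and the corresponding function $w$ have the following properties:
\begin{enumerate}
\item[{\rm i)}] every zero of $B$ in $O$ is non-degenerate and different from the origin;
\item[{\rm ii)}] every point of $O\setminus\{0\}$ with $w\ne0$ is free for $S+Gg$;
\item[{\rm iii)}] at every point of $O\setminus\{0\}$ with $B\ne0$, at least one of the numbers $(B\cdot\nabla)^kw$, $0\le k\le3$, is non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
i) For $b\in\R^3$, formula \eqref{entire} gives a solution $\psi=a(r)\,b\cdot x$ with $a\ge1$ and $a'\ge0$. By \eqref{sph}, the map $b\mapsto B[\psi](x)$ multiplies the radial part of $b$ by $2a$ and the tangential part by $2a+ra'$; at $x=0$ it is $b\mapsto2b$. So $g\mapsto B[Gg](x)$ maps $\CF$ onto $\R^3$ for every $x\in K$. By Sard's theorem in its parametric form, $0$ is a regular value of $B|_O$ for almost every $g$. If $0\in O$, then $B(0)=0$ only for $g$ in a proper affine subspace.

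ii) We regard the matrix \eqref{matrix} of $S+Gg$ as a function of $(x,g)$, using a chart of the unit sphere. We claim that its differential with respect to $g$ is surjective wherever $x\in O\setminus\{0\}$ and $w\neq0$. Call $j+|\alpha|$ the order of an entry.

Fix $(x,g)$ and $k\in\{1,\dots,9\}$, and let $\Pi$ be a homogeneous harmonic polynomial of degree $k+2$. By Lemma \ref{runge} and \eqref{entire}, there is a $\dot g\in\CF$ with $G\dot g=\Pi(z)+O(|z|^{k+3})$. The variations in the direction $\dot g$ satisfy
\begin{equation}\label{var}
 \dot B=O(|z|^k),\qquad \dot w=|x|^3\,\partial_n^2\Pi(z)+O(|z|^{k+1}),\qquad n:=x/|x|.
\end{equation}
Here $\partial_n^2\Pi$ is an arbitrary homogeneous harmonic polynomial of degree $k$. Indeed, such polynomials form a space of dimension $2k+1$, and $\partial_n$ has a two-dimensional kernel in every positive degree.

By \eqref{var}, the entries of order less than $k$ do not vary. In an entry of order $k$ the coefficients of $D$ are differentiated at most $k-1$ times. Up to a common non-zero factor, its variation is therefore obtained by applying to $\partial_n^2\Pi$ the constant coefficient operator with symbol $\tau^j\xi_1^{\alpha_1}\xi_2^{\alpha_2}$. Here $\tau,\xi_1,\xi_2$ are the symbols of $D,\partial_1,\partial_2$ at $x$; they are independent linear forms in $\xi\in\R^3$.

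A homogeneous operator of order $k$ annihilates all harmonic polynomials of degree $k$ only if its symbol is divisible by $|\xi|^2$. For $k=1$ this forces the symbol to vanish. For $k\ge2$, a non-trivial combination of our symbols is $\tau^{k-2}$ times a non-zero quadratic form which vanishes on the line $\xi_1=\xi_2=0$. So it is not divisible by the irreducible definite form $|\xi|^2$. Hence the entries of order $k$ can be varied arbitrarily. Thus the differential is block triangular with surjective diagonal blocks, and the claim is proved.

The $5\times8$ matrices of rank at most $4$ form a finite union of manifolds of codimension at least $4$. So the pairs $(x,g)$ which violate ii) lie in countably many manifolds of dimension less than $\dim\CF$. Their projections to $\CF$ are null sets.

iii) Where $B\ne0$, the symbol $(B(x)\cdot\xi)^k$ is not divisible by $|\xi|^2$. Using \eqref{var} for $k=0,\dots,3$, we see as in ii) that the four numbers define a submersion into $\R^4$. Its zero set has codimension $4$ and hence projects to a null set.
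\end{proof}

\begin{lemma}\label{nulls}
Let $S$ be smooth near $x_0\ne0$, and let $x_0$ be a non-degenerate zero of $B[S]$. For every neighbourhood $O$ of $x_0$ and every $\delta>0$ there is a $\psi\in C_c^\infty(O)$ such that $|B[\psi]|<\delta$, the fields $B[S+\psi]$ and $B[S]$ have the same zeros, and $L(S+\psi)=0$ near $x_0$.
\end{lemma}

\begin{proof}
We may assume that $O$ is a small ball and that $x_0$ is the only zero in $\overline O$. Put $r_0:=|x_0|$. We modify $S$ three times and call the result $S$ each time. Each step changes the field by as little as we please and keeps $x_0$ as its only zero in $\overline O$, and this zero remains non-degenerate.

\emph{Step 1: $LS(x_0)=0$.} Add
\[
 \psi=\tfrac12\,LS(x_0)\,\chi_1(\om)\,(r-r_0)^2\chi_2\big((r-r_0)/\eps\big),
\]
where $\chi_1$ and $\chi_2$ are cut-off functions with small supports which equal $1$ near $x_0/r_0$ and near $0$, respectively. By \eqref{sph}, we have $B[\psi]=O(\eps)$, and $B[\psi]$ vanishes in a neighbourhood of $x_0$ which does not depend on $\eps$. So any small $\eps$ will do.

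\emph{Step 2: in addition, $\nabla LS(x_0)=0$.} For a homogeneous cubic polynomial $C(z)$, formula \eqref{BS} gives
\[
 B[C]=M_Cz+O(|z|^2),\qquad M_Cz:=\nabla(x_0\cdot\nabla C)-x_0\Delta C.
\]
Let $\CM$ be the space of linear maps $z\mapsto\Sigma z+a\times z$, where $\Sigma$ is symmetric and trace-free and $a\perp x_0$. By \eqref{ident}, it contains all $M_C$ and also the Jacobian $M_0$ of $B[S]$ at $x_0$. Choose the axes so that $x_0=(0,0,r_0)$. Then
\[
 M_Cz=r_0\,\big(\partial_1\partial_3C,\ \partial_2\partial_3C,\ -\partial_1^2C-\partial_2^2C\big).
\]
The seven cubics $z_3z_iz_j$, $z_3^2z_i$, $z_i^3$ with $i,j\in\{1,2\}$ show that $C\mapsto M_C$ is onto $\CM$.

The two sets $\{M\in\CM:\pm\det M>0\}$ are path connected. To see this it suffices to treat the sign $+$. We have $\det M=\det\Sigma+a\cdot\Sigma a$. The matrices $\Sigma$ with $\det\Sigma>0$ are those with one positive and two negative eigenvalues, and they form a path connected set. If $\det M>0$ and $\det\Sigma>0$, we can shrink $a$ to $0$. If $\det M>0$ and $\det\Sigma\le0$, then $a\cdot\Sigma a>0$. In this case we first enlarge $a$ by a big factor and then move $\Sigma$ along a segment to $3|a|^{-2}a\otimes a-I$, which leads back to the previous case.

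Now choose $C$ with $\nabla\Delta C=\nabla LS(x_0)$. The harmonic cubic $2z_3^3-3z_3(z_1^2+z_2^2)$ has the invertible matrix $6r_0\,{\rm diag}(-1,-1,2)$. Adding a multiple of it to $C$, we can achieve that $\det(M_0+M_C)$ and $\det M_0$ have the same sign. Hence there is a smooth path of cubics $C_t$, $t\in\R$, with $C_t=0$ for $t\le0$ and $C_t=C$ for $t\ge1$, such that all $M_0+M_{C_t}$ are invertible. Add
\[
 \psi(z)=C_{t(z)}(z),\qquad t(z):=\eps\log(\rho/|z|).
\]
This function vanishes for $|z|\ge\rho$ and equals $C$ near $z=0$. Uniformly for small $\eps$ and $\rho$, we have $B[\psi]=O(\rho)$ and
\[
 B[S+\psi]=\big(M_0+M_{C_{t(z)}}\big)z+O(\eps|z|+|z|^2).
\]
So no new zeros appear if $\eps$ and $\rho$ are small.

\emph{Step 3: $LS=0$ near $x_0$.} Let $S_3$ be the Taylor polynomial of order $3$ of $S$ at $x_0$. By Steps 1 and 2, $LS_3=O(|z|^2)$. The Cauchy--Kovalevskaya theorem gives a local solution of $L\psi_0=-LS_3$ with zero Cauchy data on the plane $z_3=0$. A leading homogeneous term of $\psi_0$ of degree at most $3$ would be harmonic with zero Cauchy data; so $\psi_0=O(|z|^4)$. Add $\psi=\chi(z/\eps)(S_3+\psi_0-S)$, where $\chi$ is a cut-off function equal to $1$ near $0$. Then $B[\psi]=O(|z|^2)$ uniformly in $\eps$, and so any small $\eps$ will do.
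\end{proof}

\section{A wave perturbation and the estimate for one layer}\label{s4}

In this section we perturb the field in a thin layer near a free point $x_*$. The aim is to bring one solution of \eqref{trans} much closer to another one.

On the sphere through $x_*$ we choose coordinates $y=(y_1,y_2)$, centred at $x_*$, with ${\rm d}y_1\wedge{\rm d}y_2=w\dd\om$. We extend them by $Dy=0$. Because $\partial_rw+\Delta_\om V=0$, the flow of $D$ preserves $w\dd\om$, and so the same relation holds on the neighbouring spheres. In the coordinates $(r,y)$ the operator $D$ is the partial derivative with respect to $r$, and
\[
 \{a,b\}=w\,[a,b],\qquad [a,b]:=\partial_1a\,\partial_2b-\partial_2a\,\partial_1b,\qquad \partial_i:=\partial/\partial y_i.
\]
Choose a set $\CJ\subset\{0,\dots,7\}$ of five indices for which the corresponding submatrix $A$ of \eqref{matrix} is invertible at $x_*$. Put $Y_c:=[-c,c]^2$. We call a compact coordinate neighbourhood $I_*\times Y_c\subset\Omega$ of $x_*$ an \emph{admissible box} if on it $r>0$, $w\ne0$, and
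\begin{equation}\label{adm}
 \|A-A(x_*)\|\le\tfrac12\,\|A(x_*)^{-1}\|^{-1}.
\end{equation}
All sufficiently small boxes are admissible. We fix such a box, a compact interval $I\subset I_*$, and a smooth solution $(\ph^+,m^+)$ of \eqref{trans} on $I\times Y_c$. All constants may depend on these data.

Let $\sigma$ be smooth with compact support in the interior of $I\times Y_c$. If $s$ is replaced by $s+\sigma$, then $w$, $V$, $f$ change by
\[
 \tilde w=-\Delta_\om\sigma,\qquad \tilde V=\partial_r\sigma,\qquad \tilde f=\la\sigma-\partial_r^2\sigma+\tilde w/r^2.
\]
The symbols $D$, $h$, $y$ continue to refer to the unperturbed field. Suppose that $W:=w+\tilde w$ has no zeros, and put $\tilde v:=W^{-1}\no(V+\tilde V)-w^{-1}\no V$. Then $(\ph^++p,\,m^++q)$ solves the perturbed system \eqref{trans} if and only if $e=(p,q)$ satisfies
\begin{equation}\label{lin}
 \CL_\sigma e=R_\sigma,\qquad R_\sigma:=\CN(\sigma)-\CN(0),
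\end{equation}
where
\begin{align*}
 \CL_\sigma e&:=\binom{Dp+\tilde v\cdot\no p}{Dq+\tilde v\cdot\no q+W^{-1}\{p,r^2/W\}},\\[1mm]
 \CN(\sigma)&:=\binom{W^{-1}\{f+\tilde f,V+\tilde V\}-\tilde v\cdot\no\ph^+}
 {-r^2W^{-1}\dv_\om\big(W^{-1}\no(f+\tilde f)\big)-W^{-1}\{\ph^+,r^2/W\}-\tilde v\cdot\no m^+}.
\end{align*}
In particular, $\CL_0e=(Dp,\,Dq+[p,h])$. The system \eqref{lin} is a triangular linear transport system. It has a unique smooth solution for smooth data on a cross-section $r={\rm const}$.

For $c/2\le c'<c$, let $\CE_{c'}$ be the space of pairs $e=(p,q)$ of smooth functions of $y$ which are supported in $Y_{c'}$ and satisfy $\int p\dd y=\int q\dd y=0$. We use the seminorms
\[
 \|e\|_k:=\max_{|\alpha|=k}\ \sup_y\,\big(|\partial_y^\alpha p|+|\partial_y^\alpha\nabla_{\!y}p|+|\partial_y^\alpha q|\big),\qquad k\ge0.
\]

\begin{lemma}\label{means}
Let $\sigma$ have compact support in $(r',r'')\times Y_{c'}$, and let $e$ solve \eqref{lin} with $e(r')\in\CE_{c'}$. Then $e(r)$ is supported in $Y_{c'}$ for all $r$, and $e(r'')\in\CE_{c'}$.
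\end{lemma}

\begin{proof}
For $y\notin Y_{c'}$ the system reads $\CL_0e=0$, which gives the first claim. Now subtract the conservation laws \eqref{cons} for $s$ from those for $s+\sigma$. All differences are supported in $Y_{c'}$. Hence $\int(W(\ph^++p)-w\ph^+)\dd\om$ and $\int(W(m^++q)-wm^+)\dd\om$ do not depend on $r$. At $r'$ and $r''$ they equal $\int p\dd y$ and $\int q\dd y$, up to the sign of $w$.
\end{proof}

The construction depends on a large parameter $\theta$. We write $a\in\CO(M)$ if
\[
 |D^j\partial_y^\alpha a|\le C_{j,\alpha}\,M\,\theta^{j+|\alpha|}\quad\text{for all } j,\alpha,
\]
and $a\in\CO_y(M)$ if this holds for $j=0$. Here and below, constants do not depend on $\theta$, on the subintervals and squares that occur, or on the data $e$. The letter $d$ stands for absolute exponents, which may increase from line to line.

If $g\in\CO(M)$ is supported in $y\in Y_{c'}$ and $\int g\dd y=0$, then
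\begin{equation}\label{div}
 g=\partial_1g_1+\partial_2g_2\quad\text{with } g_1,g_2\in\CO(M)\text{ supported in } y\in Y_{c'}.
\end{equation}
Indeed, fix $\chi_0\in C_c^\infty(-c/2,c/2)$ with integral $1$, and put $g_0(y_2):=\int g\dd y_1$. Then we can take $g_1:=\int_{-\infty}^{y_1}(g-\chi_0g_0)$ and $g_2:=\chi_0(y_1)\int_{-\infty}^{y_2}g_0$.

The next lemma shows that a source in the first equation suffices to steer both $p$ and $q$ to zero. It is the only place where freeness is used.

\begin{lemma}\label{steer}
Let $J=[r',r'']\subset I$ have length at least $1/\theta$, and let $\bar e=(\bar p,\bar q)\in\CE_{c'}$ belong to $\CO(\eps)$. Then there are $E_0=(P,Q)$ and $\gamma_1,\gamma_2$ in $\CO(\theta^d\eps)$, supported in $J\times Y_{c'}$, such that $\gamma_1,\gamma_2$ vanish outside the middle third of $J$ and
\[
 \CL_0E_0=(\partial_1\gamma_1+\partial_2\gamma_2,\,0),\qquad E_0(r')=\bar e,\qquad E_0(r'')=0.
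\]
\end{lemma}

\begin{proof}
Choose $\rho(r)\ge0$ in $\CO(\theta)$ with integral $1$ and support in the middle third of $J$. Put $\eta(r):=\int_r^{r''}\rho$ and $H_j(y):=\int_J\rho\,D^jh\dd r$ for $j\in\CJ$. The bound \eqref{adm} is preserved under averaging in $r$. So there are unique functions $\mu_j(y)$, with uniformly bounded derivatives of each order, such that
\[
 \sum_{j\in\CJ}\mu_j\nabla_{\!y}H_j=0,\qquad \sum_{j\in\CJ}\mu_j\nabla_{\!y}^2H_j={\rm Id}.
\]
The function $\hat q:=\bar q-\int_J\eta\,[\bar p,h]\dd r$ has integral zero. By \eqref{div} we can write $\hat q=\partial_2X_1-\partial_1X_2$ with $X=(X_1,X_2)$ supported in $Y_{c'}$. Let $p_j:=\dv_y(\mu_jX)$. Differentiating the first relation for the $\mu_j$ and using the second, we obtain
\[
 \sum_jp_j\nabla_{\!y}H_j=\sum_j(X\cdot\nabla_{\!y}\mu_j)\nabla_{\!y}H_j=-X.
\]
Since $[p_j,H_j]=\partial_1(p_j\partial_2H_j)-\partial_2(p_j\partial_1H_j)$, it follows that $\sum_j[p_j,H_j]=\hat q$. Now define
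\[
 P:=\eta\,\bar p+\sum_{j\in\CJ}(-1)^j\rho^{(j)}p_j,\qquad Q(r):=\bar q-\int_{r'}^r[P,h].
\]
Integration by parts in $r$ gives $Q(r'')=\hat q-\sum_j[p_j,H_j]=0$. The function $DP$ vanishes outside the middle third of $J$, and its integral over $y$ is zero for every $r$. So \eqref{div} yields $\gamma_1$ and $\gamma_2$. The bounds are clear from the formulas.
\end{proof}

We now produce this source, up to a small error, by waves.

\begin{proposition}\label{layer}
There are constants $\theta_*$ and $C_k$, $d_k$, $k\ge0$, with the following property. Let $\theta\ge\theta_*$, let $J=[r',r'']\subset I$ and $c/2\le c'<c''<c$ with $r''-r'\ge1/\theta$ and $c''-c'\ge1/\theta$, and let $e'\in\CE_{c'}$ with $\eps:=\|e'\|_0\le\theta$. Then there is a smooth $\sigma$ with compact support in the interior of $J\times Y_{c''}$ such that
\begin{enumerate}
\item[{\rm i)}] $|B[\sigma/r]|\le1/\theta$, $|\tilde w|\le|w|/2$, and $\|\sigma\|_{C^k}\le C_k\theta^{d_k}\eps^{1/2}$ for all $k$;
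\item[{\rm ii)}] the solution of \eqref{lin} with $e(r')=e'$ has a value $e'':=e(r'')\in\CE_{c''}$ with
\begin{equation}\label{key}
 \|e''\|_0+\theta^{-k}\|e''\|_k\le C_k\big(\theta^{-k}\|e'\|_k+\theta^{-1}\eps+\theta^{-k}\big),\qquad k\ge0.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
If $\eps=0$, we take $\sigma=0$. So let $\eps>0$.

\emph{Step 1: smoothing.} Let $K_\theta$ be the convolution in $y$ with $\theta^2\phi(\theta y)$, where $\phi$ is a real Schwartz function whose Fourier transform equals $1$ near $0$. Taylor's formula gives
\begin{equation}\label{moll}
 \sup|\nabla_{\!y}^j(g-K_\theta g)|\le C_k\,\theta^{j-k}\sup|\nabla_{\!y}^kg|,\qquad 0\le j\le k.
\end{equation}
Put $\bar c:=(c'+c'')/2$. Choose $\chi_1(y)\in\CO(1)$ supported in $Y_{\bar c}$ and equal to $1$ on $Y_{c'}$, and let $\chi_2(y):=\chi_0(y_1)\chi_0(y_2)$. Then
\[
 \bar e:=\chi_1K_\theta e'-\chi_2\int\chi_1K_\theta e'\dd y
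\]
belongs to $\CE_{\bar c}$ and to $\CO(\eps)$. Moreover,
\[
 e'-\bar e=\chi_1(e'-K_\theta e')-\chi_2\int\chi_1(e'-K_\theta e')\dd y.
\]
We apply \eqref{moll}, with $k+1$ in place of $k$ for the gradient of the first component, and obtain
\begin{equation}\label{rest}
 \theta^{-j}\|e'-\bar e\|_j\le C_k\,\theta^{-k}\|e'\|_k,\qquad 0\le j\le k.
\end{equation}
Let $E_0$, $\gamma_1$, $\gamma_2$ be given by Lemma \ref{steer} for $\bar e$.

\emph{Step 2: the waves.} Put $\kappa:=\theta^\nu$ and $\beta:=(\eps/\kappa)^{1/2}\le(\theta/\kappa)^{1/2}$. None of the finitely many exponents $d$ in this proof depends on $\nu$. We fix the integer $\nu$ so large that, for all of them,
\begin{equation}\label{nu}
 \theta^d\kappa^{-1/2}\le\theta^{-3},\qquad\text{and hence}\qquad \theta^d\beta\le\theta^{-2}.
\end{equation}
Choose $\chi\in\CO(1)$ with compact support in the interior of $J\times Y_{c''}$, and equal to $1$ near the product of the middle third of $J$ with $Y_{\bar c}$. Define
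\[
 a_1:=\frac{\gamma_1}{\kappa\beta},\qquad b_1:=\beta\chi y_2,\qquad a_2:=\frac{\gamma_2}{2\kappa\beta},\qquad b_2:=-\beta\chi y_1 .
\]
These functions belong to $\CO(\theta^d\beta)$, and
\begin{equation}\label{brackets}
 \kappa[a_1,b_1]+2\kappa[a_2,b_2]=\partial_1\gamma_1+\partial_2\gamma_2.
\end{equation}
The perturbation is
\[
 \sigma:=\sum_{l=1}^2\frac1{l\kappa}\,\big(a_l\sin l\kappa r-b_l\cos l\kappa r\big).
\]

By a \emph{wave of size} $M$ we mean a sum $\sum_{1\le|l|\le3}\zeta_l\,{\rm e}^{{\rm i}l\kappa r}$ with coefficients $\zeta_l\in\CO(\theta^dM)$ supported in $\supp\chi$. We write $a\prec M$ for $a\in\CO_y(\theta^dM)$. The operators $\no$, $\Delta_\om$, and $\partial_r-D$ contain only derivatives with respect to $y$. Therefore $\tilde w$ is a wave of size $\beta/\kappa$, and
\begin{equation}\label{waves}
\begin{aligned}
 \tilde V&=\sum_{l=1}^2\big(a_l\cos l\kappa r+b_l\sin l\kappa r\big)+\text{a wave of size }\beta/\kappa,\\
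 \tilde f&=\sum_{l=1}^2l\kappa\big(a_l\sin l\kappa r-b_l\cos l\kappa r\big)+\text{a wave of size }\beta.
\end{aligned}
\end{equation}
Together with \eqref{sph} and \eqref{nu}, this proves i) if $\theta_*$ is large. It also shows that $\CL_\sigma-\CL_0$ is a first order operator in $y$ with coefficients $\prec\beta$.

\emph{Step 3: the right-hand side.} We claim that
\begin{equation}\label{expand}
 R_\sigma=(\partial_1\gamma_1+\partial_2\gamma_2,\,0)+R'+R'',
\end{equation}
where $R'$ is a wave of size $\kappa\beta$ and $R''\prec\beta^2$.

The terms of $R_\sigma$ without $\tilde f$ form a fixed smooth function of $(r,y)$ and of $\tilde w$, $\nabla_{\!y}\tilde w$, $\nabla_{\!y}\tilde V$, which vanishes when the last three arguments do. Its linear part is a wave of size $\beta$. By Taylor's formula and \eqref{nu}, the rest is $\prec\beta^2$.

In the terms with $\tilde f$ we replace $W$ by $w$. The error is $\prec(\kappa\beta)(\beta/\kappa)=\beta^2$, and what remains is
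\[
 \big([\tilde f,V],\ -w^{-1}\dv_\om(h\no\tilde f)\big)+\big([\tilde f,\tilde V],\,0\big).
\]
The first summand is a wave of size $\kappa\beta$. In the second one we keep only the leading terms of \eqref{waves}, again with an error $\prec\beta^2$. The products of different frequencies give a wave of size $\kappa\beta^2\le\kappa\beta$. For equal frequencies we use the identity
\[
 [a\sin t-b\cos t,\ a\cos t+b\sin t]=[a,b],\qquad t=l\kappa r.
\]
Now \eqref{brackets} yields \eqref{expand}.

\emph{Step 4: an approximate solution.} Write $R'=\sum_l\zeta_l\,{\rm e}^{{\rm i}l\kappa r}$. For an integer $N\ge1$ put
\[
 E_1:=\sum_l{\rm e}^{{\rm i}l\kappa r}\sum_{j=0}^{N-1}\frac{(-\CL_0)^j\zeta_l}{({\rm i}l\kappa)^{j+1}}.
\]
The operator $\CL_0$ maps $\CO(M)$ into $\CO(\theta M)$, and $\CL_0({\rm e}^{{\rm i}l\kappa r}\zeta)={\rm e}^{{\rm i}l\kappa r}({\rm i}l\kappa+\CL_0)\zeta$. Hence $E_1$ is a wave of size $\beta$, and $\CL_0E_1-R'\prec\kappa(\theta/\kappa)^N$. Here the constants depend on $N$, but the exponents $d$ do not. Consequently,
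\begin{align*}
 \widehat R:=R_\sigma-\CL_\sigma(E_0+E_1)&=R''+(R'-\CL_0E_1)-(\CL_\sigma-\CL_0)(E_0+E_1)\\
 &\prec\beta^2+\beta\eps+\kappa(\theta/\kappa)^N.
\end{align*}
Note that $\beta^2+\beta\eps\le2\theta\,\eps\kappa^{-1/2}$. Given $k$, we use \eqref{nu} and choose $N$ so large that $\widehat R\in\CO_y(\theta^{-2}\eps+\theta^{-k-1})$. This choice does not affect $\sigma$. It follows that
\begin{equation}\label{resid}
 \theta^{-j}\|\widehat R(r)\|_j\le C_k\,(\theta^{-1}\eps+\theta^{-k}),\qquad 0\le j\le k,\quad r\in J.
\end{equation}

\emph{Step 5: the remainder.} The difference $(\hat p,\hat q):=e-E_0-E_1$ solves $\CL_\sigma(\hat p,\hat q)=\widehat R$. It equals $e'-\bar e$ at $r'$ and $e''$ at $r''$. The vector $U:=(\hat p,\nabla_{\!y}\hat p,\hat q)$ satisfies a system
\[
 DU+\tilde v\cdot\no U+\Gamma U=(\widehat R_1,\nabla_{\!y}\widehat R_1,\widehat R_2),
\]
in which $\tilde v\in\CO_y(\theta^{-1})$ and the matrix $\Gamma$ belongs to $\CO_y(1)$, by \eqref{nu}. Hence the functions $\theta^{-|\alpha|}\partial_y^\alpha U$, $|\alpha|\le k$, satisfy a linear system along the integral curves of $D+\tilde v\cdot\no$ whose coefficients are bounded independently of $\theta$. Gronwall's inequality, \eqref{rest}, and \eqref{resid} give \eqref{key}. Finally, $e''\in\CE_{c''}$ by Lemma \ref{means}.
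\end{proof}

\begin{remark}
The mechanism is most easily seen in planar geometry with $\la=0$. The fields $B=(\beta\cos\kappa x_3,\,\beta\sin\kappa x_3,\,1)$ and $u=\kappa\beta\,(\sin\kappa x_3,\,-\cos\kappa x_3,\,0)$ satisfy $u\times B=\curl B+\nabla(\kappa\beta^2x_3)$. So a weak wave with horizontal current supports a vertical potential gradient $\kappa\beta^2$.
\end{remark}

\section{An iteration and the gluing theorem}\label{s5}

We now apply Proposition \ref{layer} in a sequence of adjacent layers. Each layer is placed in a part of the field that has not yet been perturbed, and so the constants in \eqref{key} are the same at every step.

\begin{theorem}\label{glue}
Let $I_*\times Y_c$ be an admissible box for $S$, and let $I\subset I_*$ be a compact interval of positive length. Let $(u^-,\ph^-)$ and $(u^+,\ph^+)$ be smooth solutions of \eqref{ohm} on $I\times Y_c$ which coincide for $y\notin Y_{c/2}$. Suppose that the fields
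\[
 u^--u^+\qquad\text{and}\qquad(\ph^--\ph^+)\,B[S]
\]
have zero flux through a cross-section $r={\rm const}$. Then for every $\delta>0$ there are a smooth $\psi$ with compact support in the interior of $I\times Y_c$, and a smooth solution $(u,\ph)$ of \eqref{ohm} for $S+\psi$ on $I\times Y_c$, such that
\begin{enumerate}
\item[{\rm i)}] $|B[\psi]|<\delta$;
\item[{\rm ii)}] $(u,\ph)$ equals $(u^-,\ph^-)$ near $r=\min I$, equals $(u^+,\ph^+)$ near $r=\max I$, and equals both for $y\notin Y_{3c/4}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(\ph^\pm,m^\pm)$ be the corresponding solutions of \eqref{trans}, and put $e^-:=(\ph^--\ph^+,\,m^--m^+)$. Up to sign, the two fluxes are the integrals over $y$ of the components of $e^-$. Since $\CL_0e^-=0$, we have $e^-(r)\in\CE_{c/2}$ for all $r\in I$. For $n\ge0$ set
\[
 r_n:=\min I+\big(\tfrac34-2^{-n-1}\big)|I|,\qquad c_n:=\big(\tfrac34-2^{-n-2}\big)c,\qquad \theta_n:=\exp\big((n+n_0)^2\big).
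\]
We take $n_0\ge3$ so large that $\theta_0>\max\{\theta_*,1/\delta,\|e^-(r_0)\|_0\}$ and that, for all $n$,
\[
 r_{n+1}-r_n\ge1/\theta_n,\qquad c_{n+1}-c_n\ge1/\theta_n,\qquad \theta_{n+1}\ge3C_0\theta_n.
\]

Let $e_0:=e^-(r_0)$. Suppose that $e_n\in\CE_{c_n}$ is given and $\eps_n:=\|e_n\|_0\le\theta_n$. Proposition \ref{layer} with $\theta=\theta_n$ and $J=[r_n,r_{n+1}]$ yields a function $\sigma_n$ and a final value $e_{n+1}\in\CE_{c_{n+1}}$. By \eqref{key} with $k=0$, we have $\eps_{n+1}\le3C_0\theta_n\le\theta_{n+1}$. So the construction can be continued indefinitely.

Fix $k\ge2$ and put $t_n:=\theta_n^{-k}\|e_n\|_k+\theta_n^{-1}\eps_n+\theta_n^{-k}$. By \eqref{key},
\[
 \eps_{n+1}\le C_kt_n,\qquad t_{n+1}\le(C_k+1)\Big(\Big(\frac{\theta_n}{\theta_{n+1}}\Big)^{k}+\frac1{\theta_{n+1}}\Big)\,t_n.
\]
Since $\theta_n/\theta_{n+1}={\rm e}^{-2(n+n_0)-1}$, the factor in front of $t_n$ in the second inequality is at most $(\theta_n/\theta_{n+1})^{k-1}$ for large $n$. Thus $\theta_n^{k-1}t_n$ is bounded. Because $k$ is arbitrary and $\theta_{n+1}\le\theta_n^2$, we conclude that
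\[
 \eps_n=O(\theta_n^{-M})\quad\text{for every }M.
\]

By Proposition \ref{layer} i), the series $\sigma:=\sum_n\sigma_n$ therefore converges in every $C^k$. Its terms have disjoint supports. So $\psi:=\sigma/r$ satisfies i), and $W$ has no zeros. The support of $\sigma$ lies in $[r_0,r_\infty]\times Y_{3c/4}$, where $r_\infty:=\lim r_n<\max I$.

Let $e=(p,q)$ be the solution of \eqref{lin} for this $\sigma$ which equals $e^-$ for $r\le r_0$. It is smooth on $I\times Y_c$ and supported in $y\in Y_{3c/4}$. By uniqueness, $e(r_n)=e_n$ for all $n$. Hence $e(r_\infty)=0$, and so $e=0$ for $r\ge r_\infty$. Put $\ph:=\ph^++p$ and $m:=m^++q$, and define $u$ by \eqref{uform} for $S+\psi$. By Proposition \ref{scalar}, the pair $(u,\ph)$ solves \eqref{ohm}, and it satisfies ii).
\end{proof}

\section{Construction of the flow}\label{s6}

In this section we combine the results of Section \ref{s3} with the gluing theorem.

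\begin{theorem}\label{main}
Let $\la\ge0$, $S_0\in\CS$, and $\delta>0$. Then there are a divergence-free $u\in C_c^\infty(\Omega,\R^3)$ and an $S\in\CS$ such that the poloidal field $B[S]$ solves \eqref{ind}, \eqref{ext} and
\[
 \sup_{\R^3}\big|B[S]-B[S_0]\big|<\delta.
\]
If $U\subset\Omega$ is open and non-empty and $LS_0|_\Omega$ has compact support in $U$, then $u$ can be chosen with support in $U$.
\end{theorem}

\begin{proof}
We modify $S_0$ finitely many times. Each modification changes the field uniformly by as little as we please.

\emph{Step 1: reduction to the second statement.} The expansion of $S_0$ in spherical harmonics converges with all derivatives on both sides of $\partial\Omega$. So we may assume that it is finite. Let $a(r)$ be a coefficient of degree $l$ of $rS_0$. Let $a_*$ solve $a_*''=(\la+l(l+1)r^{-2})a_*$ with the same value and derivative as $a$ at $r=1$. For $r<1$ we replace $a$ by
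\[
 a+\chi\big((1-r)/\eps\big)(a_*-a),
\]
where $\chi$ is a cut-off function equal to $1$ near $0$. We do this for every coefficient. Since $a_*-a=O((1-r)^2)$, formula \eqref{sph} shows that the field changes by $O(\eps)$. The new function belongs to $\CS$ and is annihilated by $L$ on the inner side of $\partial\Omega$. So from now on we assume that $LS_0$ has compact support in $U$, where $U=\Omega$ is allowed.

\emph{Step 2: preparation of the field.} Choose a ball $Z$ with $\overline Z\subset U$, and a compact neighbourhood $K\subset U$ of $K_0:=\supp LS_0\cup\overline Z$. We add $Gg$ with a small $g\in C_c^\infty(Z)$ as in Lemma \ref{generic} i). Then the field has only finitely many zeros in $K_0$. At each of them we apply Lemma \ref{nulls}, in disjoint neighbourhoods inside $K$ which contain no other zero. We obtain $S_1\in\CS$ such that $\supp LS_1$ is a compact subset of $U$ on which $B[S_1]\ne0$.

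Next we choose a ball $Z'$ and a compact neighbourhood $K'\subset U$ of $\supp LS_1\cup\overline{Z'}$ such that $B[S_1]\ne0$ on $K'$. We apply Lemma \ref{generic} with $Z'$, $K'$, and a small $g$, and put $S_2:=S_1+Gg$. Let $O$ be the interior of $K'$. Then $\supp LS_2\subset O$, and $B:=B[S_2]$ has no zeros in $O$. By parts ii) and iii) of the lemma, every arc of a field line in $O$ contains a free point.

\emph{Step 3: flux tubes.} Let $\Phi_t$ be the flow of $B$, and let $x\in\supp LS_2$. Choose $t_*>0$ such that $x_*:=\Phi_{t_*}(x)$ is free and the arc from $x$ to $x_*$ is embedded in $O$. Let $I_*\times Y_c\subset O$ be an admissible box around $x_*$. For small $\eta\in(0,t_*)$ and $c'\in(0,c/2)$, the map
\[
 (t,y)\mapsto\Phi_t(|x_*|,y),\qquad -t_*-\eta<t<\eta,\quad y\in(-c',c')^2,
\]
is a diffeomorphism onto an open tube $\CT\subset O$. The part $O_x$ of $\CT$ where $t<-\eta$ is a neighbourhood of $x$. There is an open interval $I_x\subset I_*$ around $|x_*|$ such that $I_x\times(-c',c')^2$ lies in the part where $|t|<\eta$.

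Finitely many sets $O_{x_i}$ cover $\supp LS_2$. By a partition of unity we write $LS_2=\sum_ig_i$ with $g_i\in C_c^\infty(O_{x_i})$. Then $F[S_2]=\sum_iF_i$ with $F_i:=\curl(g_ix)$. Since $B$ is poloidal,
\begin{equation}\label{helicity}
 \int_\Omega B\cdot F_i\dd x=\int_\Omega g_i\;x\cdot\curl B\dd x=0.
\end{equation}

\emph{Step 4: a solution with jumps.} In the $i$-th tube we integrate along the field lines, starting from zero, and define $\ph_i$, $\mu_i$, $u_i$ by
\[
 B\cdot\nabla\ph_i=-B\cdot F_i,\qquad v_i:=\frac{B\times(F_i+\nabla\ph_i)}{|B|^2},\qquad B\cdot\nabla\mu_i=-\dv v_i,\qquad u_i:=v_i+\mu_iB.
\]
Since $F_i+\nabla\ph_i\perp B$, we have
\begin{equation}\label{piece}
 u_i\times B-\nabla\ph_i=F_i,\qquad \dv u_i=0.
\end{equation}
The pair $(u_i,\ph_i)$ vanishes near the initial end of the tube and for $y$ outside a compact subset of $(-c',c')^2$. Let $(\hat u_i,\hat\ph_i)$ be its restriction to $I_{x_i}\times(-c',c')^2$, extended by zero to $I_{x_i}\times Y_c$. Here $c$, $c'$, and $y$ refer to the $i$-th box. This pair is smooth and solves \eqref{piece} with $F_i$ replaced by $0$.

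Choose distinct radii $\rho_i\in I_{x_i}$, and let $\Sigma_i:=\{\rho_i\}\times Y_{c/2}$ in the $i$-th box. We apply the divergence theorem to the part of the tube before $\Sigma_i$. It shows that $\hat u_i$ has zero flux through $\Sigma_i$. Because $\dv(\ph_iB)=-B\cdot F_i$, the same holds for $\hat\ph_iB$, by \eqref{helicity}.

Now we replace $(u_i,\ph_i)$ by zero on the part of the tube beyond $\Sigma_i$, extend it by zero outside the tube, and sum over $i$. The resulting pair $(u,\ph)$ has compact support in $O$. Away from the sets $\Sigma_i$ it is smooth and solves \eqref{ohm} for $S_2$.

\emph{Step 5: removal of the jumps.} Choose disjoint compact intervals $I_i\subset I_{x_i}$ with $\rho_i$ in the interior of $I_i$. On $I_i\times Y_c$, the pair $(u,\ph)$ is the sum of a smooth pair and of $(\hat u_i,\hat\ph_i)$ multiplied by the indicator function of one side of $r=\rho_i$. Hence its restrictions to $r<\rho_i$ and to $r>\rho_i$ extend to smooth solutions $(u^-,\ph^-)$ and $(u^+,\ph^+)$ of \eqref{ohm} on $I_i\times Y_c$, and their difference is $\pm(\hat u_i,\hat\ph_i)$. By Step 4, they satisfy the assumptions of Theorem \ref{glue}.

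In each of these disjoint boxes we replace $(u,\ph)$ by the solution given by that theorem, and we add the corresponding function $\psi_i$ to $S_2$. We obtain $S\in\CS$ and a smooth solution of \eqref{ohm} in $\Omega$ with compact support in $U$. Proposition \ref{reduce} completes the proof.
\end{proof}

Taking $B[S_0]\not\equiv0$ and $\delta<\sup|B[S_0]|$, we arrive at the following result.

\medskip
\noindent{\bf Poloidal dynamo theorem.}
\emph{For every $\la\ge0$ there is a smooth, steady, incompressible flow with compact support in the ball which sustains a non-zero magnetic field ${\rm e}^{\la t}B(x)$ whose toroidal part vanishes identically.}
\medskip

\begin{remark}
The proof gives no useful bound for $u$, that is, for the magnetic Reynolds number. Also, we do not claim that $\la$ is the right-most eigenvalue. The flow may have other supercritical modes, and these may have a toroidal part.
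\end{remark}

\section{Examples}\label{s7}

We conclude with two applications of Theorem \ref{main}. The first one also shows that the theorem does not hold with $S=S_0$.

\begin{example}
Let $S_0=x_3(5-3r^2)/2$ in $\Omega$ and $S_0=x_3/r^3$ outside. Then $S_0\in\CS$, and $B[S_0]$ is an axisymmetric field which is an axial dipole outside $\Omega$. It vanishes on the circle $x_3=0$, $r^2=5/6$. On this circle
\[
 F[S_0]=\big(15+\tfrac54\la\big)\,(0,0,1)\times x
\]
has non-zero circulation. So \eqref{ohm} has no solution. Since \eqref{ind} implies \eqref{ohm} in the ball, no incompressible flow sustains this field; this is Cowling's argument \cite{Co}. Nevertheless, every uniform neighbourhood of $B[S_0]$ contains purely poloidal dynamo fields with any prescribed growth rate $\la\ge0$. In particular, for a steady or growing field that is nearly an axial dipole outside the ball, the induction equation alone implies no positive lower bound for the hidden toroidal field.
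\end{example}

\begin{example}
Let $U=\{r_1<|x|<1\}$ be a fluid shell around a solid core of the same conductivity. Choose a function $g\in C_c^\infty(U)$ which is not radial, and let $S_0=Gg$. Then $S_0$ is not radial, and so $B[S_0]\not\equiv0$ by \eqref{sph}. Theorem \ref{main} yields a purely poloidal dynamo whose flow vanishes in the core and near both boundaries of the shell. The same argument applies if $U$ is an arbitrarily small ball in $\Omega$.
\end{example}

\end{document}
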